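\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hm}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\title[Uniform rectifiability and quasisymmetric maps]{Characterising Uniformly Rectifiable Metric Spaces via Quasisymmetric Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for $n\geq 2$, uniform rectifiability is a quasisymmetric invariant of Ahlfors $n$-regular metric spaces, and that pure unrectifiability is a quasisymmetric invariant of spaces with everywhere positive and finite lower $n$-density. No connectedness is assumed. Both statements are false for $n=1$.
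\end{abstract}
\maketitle

\section{Introduction}
A subset of a metric space is \emph{$n$-rectifiable} if countably many Lipschitz images of subsets of $\mathbb R^n$ cover $\Hm^n$-almost all of it, and \emph{purely $n$-unrectifiable} if each such image meets it in an $\Hm^n$-null set. The quantitative notion, due to David and Semmes \cite{DS}, is \emph{uniform rectifiability}: the space is Ahlfors $n$-regular and a single controlled Lipschitz image covers a fixed proportion of each ball.

These properties are defined by Lipschitz maps, and it is natural to ask how much of the metric is needed to detect them. For sets of finite measure and positive lower density, Bate \cite{bate} showed that rectifiability follows from knowing the tangent spaces up to biLipschitz equivalence. For $n=1$, Bate and Valentine \cite{BV} showed that it suffices for the tangents to be connected, a condition that does not refer to length at all.

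In this article we consider quasisymmetric maps. They preserve the topology of tangent spaces, but they need not preserve rectifiable curves or null sets, even between Ahlfors regular spaces of the same dimension. We show that they nevertheless preserve uniform rectifiability in every dimension other than one.

\begin{theorem}\label{thm:main}
Let $n\geq 2$ and let $X$ be an Ahlfors $n$-regular metric space. The following are equivalent:
\begin{enumerate}
\item $X$ is uniformly $n$-rectifiable.
\item $X$ is quasisymmetrically homeomorphic to a uniformly $n$-rectifiable space.
\item There exist $\theta>0$ and $\eta$ such that, for every ball $B(x,r)\subset X$ with $r\leq\diam X$, there are a compact $E\subset[0,1]^n$ with $|E|\geq\theta$ and an $\eta$-quasisymmetric $g\colon E\to B(x,r)$ with $\diam g(E)\geq\theta r$.
\end{enumerate}
\end{theorem}

Condition (3) involves neither Lipschitz maps nor a measure on $X$. For $n=1$ the theorem fails completely: in Proposition \ref{prop:one} we give a uniformly $1$-rectifiable space that is quasisymmetric to a purely $1$-unrectifiable, Ahlfors $1$-regular space.

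The qualitative theorem needs only pointwise hypotheses. We write $H_f$ for the linear dilatation and $\Theta^n_*$ for the lower density, see \S\ref{sec:prelim}.

\begin{theorem}\label{thm:pointwise}
Let $n\geq2$, let $X,Y$ be complete separable metric spaces and let $\nu$ be a measure on $Y$. Let $E\subset X$ be an $n$-rectifiable Borel set and $f\colon E\to Y$ an injective Borel map. Suppose that, for $\Hm^n$-a.e.\ $x\in E$,
\[H_f(x)<\infty\qquad\text{and}\qquad 0<\Theta^n_*(\nu,f(x))<\infty.\]
Then $\Hm^n$-almost all of $E$ is covered by countably many compact sets on each of which $f$ is biLipschitz.
\end{theorem}

In fact one direction of curve fragments suffices, and the dimension need not be an integer: Theorem \ref{thm:alberti} treats any measure of dimension $p>1$ with an Alberti representation.

\begin{corollary}\label{cor:parts}
Let $n\geq2$ and let $X,Y$ be complete separable metric spaces, each carrying a measure whose lower $n$-density is positive and finite at every point. If $f\colon X\to Y$ is a quasisymmetric homeomorphism, then there is a Borel partition $X=R\cup P$ such that $R$ and $f(R)$ are $n$-rectifiable while $P$ and $f(P)$ are purely $n$-unrectifiable. Moreover, $R$ is a countable union of compact sets on which $f$ is biLipschitz. In particular, $X$ is purely $n$-unrectifiable if and only if $Y$ is.
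\end{corollary}

We do not claim that $f$ preserves null subsets of $P$. The density hypothesis in Theorem \ref{thm:pointwise} cannot be replaced by $\Hm^n(Y)<\infty$, since Romney \cite{romney} constructed quasisymmetric maps of $[0,1]^n$ onto spaces of finite measure that send a set of positive measure to a null set; see also \cite{NR}.

These results have consequences in Euclidean space. Combined with the theorems of Nazarov, Tolsa and Volberg \cite{NTV1,NTV2}, they show that, among compact Ahlfors $n$-regular subsets of $\mathbb R^{n+1}$ with $n\geq2$, both $L^2$ boundedness of the Riesz transform and removability for Lipschitz harmonic functions are quasisymmetric invariants. We also obtain the following statement, in which no Sobolev regularity of $f$ and no integrability of $H_f$ is assumed.

\begin{corollary}\label{cor:jacobian}
Let $f$ be a homeomorphism between domains in $\mathbb R^n$, $n\geq2$. At almost every point where $H_f$ is finite, $f$ is differentiable and its Jacobian is non-zero.
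\end{corollary}

The proofs start from the classical length--area method. Suppose that $f$ is defined on a whole cube and that, relative to its size on that cube, it contracts strongly at small scales around most points. The target has room for only so many disjoint balls, so H\"older's inequality shows that a typical line has a short image. This contradicts quasisymmetry.

When $f$ is defined only on a measurable set, a line meets the domain in a set with gaps, and all of the variation of $f$ could take place across them. Bate and Valentine, following Besicovitch, control gaps by associating disjoint balls to them and counting measure. In our situation the balls around gaps of different sizes overlap without bound. The overlap is small on average for Lebesgue measure, but it must be estimated for the measure of the target, which may be singular. We therefore stop at any cube above which too many gaps have accumulated, and cross that cube in a single step. The stopped cubes have small Lebesgue measure, and the remaining gaps satisfy a packing estimate for \emph{every} measure. This is Proposition \ref{prop:gaps}.

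We end with the closest earlier work. For maps defined on all of $\mathbb R^n$ with an Ahlfors regular image, absolute continuity follows from the work of Gehring \cite{gehring} and David and Semmes \cite{DSstrong}. Heinonen and Koskela \cite{HK} extended this to spaces with a Poincar\'e inequality, and Tyson \cite{tyson} proved the quasi-invariance of modulus in all Ahlfors regular spaces of dimension greater than one. These results rely on curves, which a uniformly rectifiable space need not contain. Semmes \cite{semmes} proved, by extending maps and metric doubling measures, that a quasisymmetric map between subsets of $\mathbb R^n$, $n\geq2$, preserves sets of positive measure, and Azzam \cite{azzam} gave a quantitative refinement. The case $Y=\mathbb R^n$ of Theorem \ref{thm:pieces} should be credited to them. Other characterisations of uniformly rectifiable metric spaces are due to Bate, Hyde and Schul \cite{BHS}, who have also found topological and density characterisations for geodesic planes \cite{BHS2}.

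In \S\ref{sec:prelim} we collect definitions and the results that we quote. The length--area estimate is proved in \S\ref{sec:gaps}. We apply it to Theorem \ref{thm:pointwise} and its corollaries in \S\ref{sec:dilatation}, and to Theorem \ref{thm:main} in \S\ref{sec:ur}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $X$ and $Y$ are complete separable metric spaces, with both metrics denoted by $d$. Closed and open balls are written $B(x,r)$ and $U(x,r)$. A \emph{measure} is a Borel measure that is finite on bounded sets, and $|E|$ is the Lebesgue measure of $E$. We give $\mathbb R^n$ the supremum norm, which affects only constants.

\subsection{Quasisymmetric maps}
\begin{definition}
Let $A\subset X$ and let $f\colon A\to Y$ be injective. Given a homeomorphism $\eta$ of $[0,\infty)$, the map $f$ is \emph{$\eta$-quasisymmetric} if, for all $x,y,z\in A$ and $t>0$,
\[d(x,y)\leq t\,d(x,z)\quad\implies\quad d(f(x),f(y))\leq\eta(t)\,d(f(x),f(z)).\]
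The \emph{linear dilatation} of $f$ at $x\in A$ is
\[H_f(x):=\limsup_{r\to0}\frac{\sup\{d(f(x),f(y)):y\in A,\ d(x,y)\leq r\}}{\inf\{d(f(x),f(z)):z\in A,\ d(x,z)\geq r\}},\]
where a quotient with zero denominator is infinite.
\end{definition}
Inverses and compositions of quasisymmetric maps are quasisymmetric, quantitatively, and such maps have $H_f\leq\eta(1)$. Restricting a map does not increase $H_f$.

\subsection{Rectifiability}
We use the theorem of Kirchheim \cite{kirchheim} that an $n$-rectifiable Borel set is, up to an $\Hm^n$-null set, a countable union of biLipschitz images of compact subsets of $\mathbb R^n$.

\begin{definition}
A space $X$ with more than one point is \emph{Ahlfors $n$-regular} if there is a $C_0$ such that
\[r^n/C_0\leq\Hm^n(B(x,r))\leq C_0r^n\]
for all balls with $r\leq\diam X$. It is \emph{uniformly $n$-rectifiable} if, in addition, there are $\theta,L>0$ such that each of these balls admits a set $A\subset[0,1]^n$ and an $Lr$-Lipschitz map $\varphi\colon A\to B(x,r)$ with $\Hm^n(\varphi(A))\geq\theta r^n$.
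\end{definition}

\begin{lemma}\label{lem:schul}
If $X$ is uniformly $n$-rectifiable, there is a $c>0$ such that each ball $B(x,r)$ with $r\leq\diam X$ admits a compact $E\subset[0,1]^n$ with $|E|\geq c$ and a map $\varphi\colon E\to B(x,r)$ with
\[cr|u-v|\leq d(\varphi(u),\varphi(v))\leq r|u-v|/c\qquad\forall\,u,v\in E.\]
\end{lemma}
\begin{proof}
Embed $X$ isometrically in $\ell_\infty$ and extend the map $\varphi$ of the definition to $[0,1]^n$. By the theorem of Schul \cite{schul}, for any $\alpha\in(0,1)$ there are $M(n,\alpha)$ closed sets on each of which $d(\varphi(u),\varphi(v))\geq\alpha Lr|u-v|$, and the image of the rest of the cube has $n$-dimensional Hausdorff content at most $C(n)\alpha(Lr)^n$. On subsets of $X$, the measure $\Hm^n$ is bounded by a multiple of the content. Thus, for $\alpha$ small, the image of one of these sets meets $B(x,r)$ in measure at least $\theta r^n/2M$. Intersect that set with $\varphi^{-1}(B(x,r))$.
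\end{proof}

\subsection{Density and cubes}
The lower and upper $p$-densities $\Theta^p_*(\mu,x)$ and $\Theta^{*p}(\mu,x)$ are the lower and upper limits of $\mu(B(x,r))/(2r)^p$ as $r\to0$. Suppose that $K$ is compact and
\begin{equation}\label{eq:regular}
r^p/N\leq\mu(B(x,r))\leq Nr^p\qquad\forall\,x\in K,\ r\leq1/N.
\end{equation}
Then $K$ is a doubling metric space. The $5r$-covering lemma gives the weak type maximal inequality on $K$, and so the Lebesgue differentiation theorem for $\mu$ holds at $\mu$-a.e.\ point of $K$.

\begin{theorem}[{\cite[Theorem 2.1]{KRS}}]\label{thm:cubes}
A doubling metric space $K$ has Borel partitions $\mathcal D_k$, $k\in\mathbb Z$, with $\mathcal D_{k+1}$ refining $\mathcal D_k$, such that each $Q\in\mathcal D_k$ contains a point $x_Q$ with
\[K\cap U(x_Q,\tfrac16 4^{-k})\subset Q\subset B(x_Q,\tfrac43 4^{-k}).\]
\end{theorem}
For these cubes we set $\ell(Q):=3\cdot4^{-k}$. Then $\diam Q\leq\ell(Q)$, and disjoint cubes satisfy
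\begin{equation}\label{eq:centres}
d(x_Q,x_{Q'})\geq\max\{\ell(Q),\ell(Q')\}/18.
\end{equation}

\subsection{Alberti representations}
Let $\Gamma$ be the set of biLipschitz maps from non-empty compact subsets of $\mathbb R$ into $X$, with the Hausdorff distance between graphs. For $L\in\mathbb N$, let $\Gamma_L$ consist of those that are $L$-biLipschitz and have domain in $[-L,L]$. As in \cite{batejams}, an \emph{Alberti representation} of a measure $\mu$ is a Borel probability measure $\pi$ on $\Gamma$, together with measures $\mu_\gamma\ll\Hm^1\llcorner\operatorname{im}\gamma$, such that $\mu=\int\mu_\gamma\,d\pi(\gamma)$.

\begin{lemma}\label{lem:alberti}
Suppose that $\mu$ has an Alberti representation, and set
\[\sigma_L(B):=\int_{\Gamma_L}|\gamma^{-1}(B)|\,d\pi(\gamma).\]
Every Borel set of positive measure contains a compact set of positive measure on which $\mu/N\leq\sigma_L\leq N\mu$, for some $L,N\in\mathbb N$.
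\end{lemma}
\begin{proof}
A set that is null for every $\sigma_L$ is $\mu$-null. Hence some $\sigma_L$ is not singular to the restriction of $\mu$ to the given set. Apply the Lebesgue decomposition to the finite measure $\sigma_L$ and use inner regularity.
\end{proof}

\section{Paths with Gaps}\label{sec:gaps}
In this section we prove the length--area estimate on which both theorems rest. It concerns only finitely many sets.

\begin{definition}[Forest]
A \emph{forest} is a finite collection $\mathcal T$ of non-empty subsets of a metric space, called cubes, each labelled with a size $\ell(Q)\in\{1,4^{-1},4^{-2},\dots\}$. We require that $\diam Q\leq\ell(Q)$, that distinct cubes of the same size are disjoint, and that each cube with $\ell(Q)<1$ is contained in a cube of size $4\ell(Q)$. Equal sets with different labels are different cubes.

We write $Q\leq R$ if $Q\subset R$ and $\ell(Q)\leq\ell(R)$. The minimal cubes are called \emph{leaves}. A \emph{path} is a finite sequence $S_1,\dots,S_m$ of leaves, and its \emph{total gap} is $\sum_{j<m}\dist(S_j,S_{j+1})$.
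\end{definition}

Any two cubes are either comparable or disjoint.

\begin{prop}\label{prop:gaps}
Let $p>1$, $C\geq1$ and $0<\varepsilon<1$. Let $\mathcal T$ be a forest, let $a\colon\mathcal T\to[0,\infty)$, and let $y_S\in Y$ be given for each leaf $S$. Suppose that:
\begin{enumerate}[label=\textbf{F\arabic*.},ref=\textbf{F\arabic*}]
\item\label{F1} Every disjoint family $\mathcal A\subset\mathcal T$ satisfies $\sum_{\mathcal A}a(Q)^p\leq C$ and $\sum_{\mathcal A}\ell(Q)^p\leq C$. If $Q\leq R$ for all $Q\in\mathcal A$, then $\sum_{\mathcal A}\ell(Q)^p\leq C\ell(R)^p$.
\item\label{F2} If $S,S'$ are leaves with $S\leq Q$, $\ell(S')\leq\ell(Q)$ and $\dist(S,S')\leq\ell(Q)$, then $d(y_S,y_{S'})\leq a(Q)$.
\item\label{F3} Every leaf satisfies $a(S)\leq\varepsilon\ell(S)$.
\end{enumerate}
Let $S_1,\dots,S_m$ be a random path such that:
\begin{enumerate}[label=\textbf{P\arabic*.},ref=\textbf{P\arabic*}]
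\item\label{P1} For each $Q\in\mathcal T$, the probability that $S_j\leq Q$ for some $j$ is at most $C\ell(Q)^{p-1}$.
\item\label{P2} The total gap is at most $1$, and its expectation is at most $\varepsilon$.
\end{enumerate}
Then
\[\mathbb E\,d(y_{S_1},y_{S_m})\leq C'\varepsilon^{1-1/p},\]
where $C'$ depends only on $C$ and $p$.
\end{prop}

\begin{proof}
For $j<m$, let $R_j$ be the smallest cube with $R_j\geq S_j$ and $\ell(R_j)\geq\dist(S_j,S_{j+1})$. If $R_j\neq S_j$, then $\ell(R_j)<4\dist(S_j,S_{j+1})$. Define
\[b(R):=\ell(R)^{1-p}\,\mathbb E\,\#\{j:R_j=R\neq S_j\},\qquad\Sigma(Q):=\sum_{R\geq Q}b(R).\]
By \ref{P2},
\begin{equation}\label{eq:b}
\sum_{R\in\mathcal T}b(R)\ell(R)^p\leq4\varepsilon.
\end{equation}
Consider the cubes that are leaves or satisfy $\Sigma>1$, and call the maximal ones \emph{terminal}. The terminal cubes are disjoint, and each leaf lies below exactly one of them. A cube strictly above a terminal cube belongs to $\mathcal U:=\{R:\Sigma(R)\leq1\}$.

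We first shorten the path. Let $T_1$ be the terminal cube above $S_1$. Given $T_i$, let $j_i$ be the last index with $S_{j_i}\leq T_i$ and, if $j_i<m$, let $T_{i+1}$ be the terminal cube above $S_{j_i+1}$. The $T_i$ are distinct. By \ref{F2}, any two leaves below $T_i$ have their points within $a(T_i)$ of each other.

For the step from $S_j$ to $S_{j+1}$ with $j=j_i$, let $Q$ be the largest of $T_i$, $T_{i+1}$ and $R_j$, choosing $R_j$ only if it is strictly larger than the other two. Then $Q$ lies above one of $S_j,S_{j+1}$, and $\ell(Q)$ bounds both their sizes and their distance. So $d(y_{S_j},y_{S_{j+1}})\leq a(Q)$. If $R_j$ was chosen, it is strictly above $T_i$, so that $R_j\in\mathcal U$ and $R_j\neq S_j$. Summing, taking expectations and using \ref{P1} gives
\begin{equation}\label{eq:twosums}
\mathbb E\,d(y_{S_1},y_{S_m})\leq3C\sum_{T\text{ terminal}}a(T)\ell(T)^{p-1}+\sum_{R\in\mathcal U}b(R)a(R)\ell(R)^{p-1}.
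\end{equation}

The terminal cubes with $\Sigma\leq1$ are leaves. By \ref{F3} and \ref{F1}, they contribute at most $C\varepsilon$ to the first sum. Let $\mathcal B$ be the family of the other terminal cubes. By \ref{F1} and \eqref{eq:b},
\[\sum_{T\in\mathcal B}\ell(T)^p\leq\sum_{T\in\mathcal B}\Sigma(T)\ell(T)^p=\sum_Rb(R)\sum_{T\in\mathcal B,\,T\leq R}\ell(T)^p\leq4C\varepsilon.\]
By H\"older's inequality, $\mathcal B$ contributes at most $C^{1/p}(4C\varepsilon)^{1-1/p}$ to the first sum.

For the second sum, associate to $R\in\mathcal U$ the interval
\[I_R:=(\Sigma(R)-b(R),\Sigma(R)]\subset(0,1].\]
Distinct comparable cubes have disjoint intervals. Hence, for each $u$, the cubes with $u\in I_R$ are disjoint, and \ref{F1} gives
\[\sum_{R\in\mathcal U}b(R)a(R)^p=\int_0^1\sum_{R\in\mathcal U:\,u\in I_R}a(R)^p\,du\leq C.\]
By H\"older's inequality with weights $b(R)$, and \eqref{eq:b}, the second sum in \eqref{eq:twosums} is at most $C^{1/p}(4\varepsilon)^{1-1/p}$.
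\end{proof}

\section{Maps of Finite Dilatation}\label{sec:dilatation}
Here the random paths come from an Alberti representation.

\begin{theorem}\label{thm:alberti}
Let $p>1$, let $\mu$ be a measure on $X$ with an Alberti representation and let $\nu$ be a measure on $Y$. Let $A\subset X$ be Borel and $f\colon A\to Y$ an injective Borel map. Suppose that, for $\mu$-a.e.\ $x\in A$,
\[0<\Theta^p_*(\mu,x)\leq\Theta^{*p}(\mu,x)<\infty,\qquad0<\Theta^p_*(\nu,f(x))<\infty,\qquad H_f(x)<\infty.\]
Then $\mu$-almost all of $A$ is covered by countably many compact sets on each of which $f$ is biLipschitz.
\end{theorem}

\begin{proof}
The hypotheses pass to Borel subsets of $A$. By exhaustion, it suffices to assume $\mu(A)>0$ and to find one such compact set of positive measure.

\emph{Step 1: Uniform constants.}
By Lusin's theorem, a countable decomposition and Lemma \ref{lem:alberti}, there are $L,N\in\mathbb N$ and a compact $K_1\subset A$ of positive measure with the following properties. The map $f$ is continuous on $K_1$, the bounds \eqref{eq:regular} hold on $K_1$, and $\mu/N\leq\sigma_L\leq N\mu$ on $K_1$. For all $x\in K_1$,
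\begin{equation}\label{eq:nu}
\nu(B(f(x),\rho))\geq\rho^p/N\quad\forall\,\rho\leq1/N,\qquad\liminf_{\rho\to0}\frac{\nu(B(f(x),\rho))}{\rho^p}<N.
\end{equation}
Finally, since $H_f<\infty$ and we may take $K_1$ of small diameter, all $x,y,z\in K_1$ satisfy
\begin{equation}\label{eq:weak}
d(x,y)\leq d(x,z)\quad\implies\quad d(f(x),f(y))\leq N\,d(f(x),f(z)).
\end{equation}
In the rest of the proof, implicit constants depend only on $p$, $L$ and $N$. For $x\in K_1$ set
\[\omega(x,r):=\max\{d(f(x),f(y)):y\in K_1\cap B(x,r)\}.\]

\emph{Step 2: The function $\omega$ is doubling.}
Let $\gamma\in\Gamma_L$, let $t_0$ be a density point of $D=\gamma^{-1}(K_1)$ and let $x=\gamma(t_0)$. Set $m=8L^2$ and, for small $r$, set $r_i=r(1-i/2m)$. For $0\leq i<m$, let $t_{i+1}$ be the largest time in $D$ with $d(\gamma(t_i),\gamma(t_{i+1}))\leq r_i$, and write $z_i=\gamma(t_i)$. Note that $t_{i+1}\leq t_i+Lr$.

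If $r$ is small enough, $D$ contains a time later than $t_{i+1}$ by at most $r/2mL$. By maximality,
\[r_{i+1}<d(z_i,z_{i+1})\leq r_i.\]
The steps therefore decrease in length, and \eqref{eq:weak} gives $d(f(z_i),f(z_{i+1}))\leq N^i\omega(x,r)$. Each step takes time at least $r/2L$, so $d(x,z_m)\geq4r$. One more use of \eqref{eq:weak} shows that $\omega(x,4r)\leq mN^m\omega(x,r)$.

This holds for all small $r$ at $\sigma_L$-a.e., and hence $\mu$-a.e., $x\in K_1$. These points are not isolated in $K_1$. We may thus choose a compact $K\subset K_1$ of positive measure and $0<r_*\leq1/5N$ such that
\begin{equation}\label{eq:doubling}
0<\omega(x,r)\leq1/N\quad\text{and}\quad\omega(x,4r)\lesssim\omega(x,r)\qquad\forall\,x\in K,\ r\leq r_*.
\end{equation}

\emph{Step 3: Packing and the upper bound.}
Suppose that $x_i\in K$ and $s_i\leq r_*$ satisfy $d(x_i,x_j)\geq s_i/100$ whenever $i\neq j$. By \eqref{eq:weak} and \eqref{eq:doubling}, $d(f(x_i),f(x_j))\gtrsim\omega(x_i,s_i)$. So the balls $B(f(x_i),c\,\omega(x_i,s_i))$ are disjoint for a small constant $c$, and \eqref{eq:nu} gives
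\begin{equation}\label{eq:packing}
\sum_i\omega(x_i,s_i)^p\lesssim\nu\Big(\bigcup_iB(f(x_i),\omega(x_i,s_i))\Big).
\end{equation}
All of these balls lie in a fixed bounded set $V$. By the $5r$-covering lemma, \eqref{eq:regular} and \eqref{eq:packing}, the set of $x\in K$ with $\omega(x,r)>Tr$ for some $r\leq r_*$ has measure $\lesssim T^{-p}\nu(V)$. Hence
\[\limsup_{r\to0}\omega(x,r)/r<\infty\qquad\text{for }\mu\text{-a.e.\ }x\in K.\]

We claim that also
\begin{equation}\label{eq:claim}
\liminf_{r\to0}\omega(x,r)/r>0\qquad\text{for }\mu\text{-a.e.\ }x\in K.
\end{equation}
This will finish the proof. Indeed, there is then a compact set of positive measure and diameter at most $1/T$ on which $r/T\leq\omega(x,r)\leq Tr$ for all $r\leq1/T$. By \eqref{eq:weak}, $d(f(x),f(y))$ is comparable to $\omega(x,d(x,y))$, so $f$ is biLipschitz on that set.

Suppose that \eqref{eq:claim} fails. After shrinking $K$, we may assume that the lower limit is zero at every point of $K$. Fix $0<\varepsilon\leq1/8L^2$.

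\emph{Step 4: Choice of a point and a scale.}
For $\gamma\in\Gamma_L$ let $D_\gamma=\gamma^{-1}(K)$, and for $j\in\mathbb N$ define
\begin{align*}
D^j_\gamma&:=\{s\in D_\gamma:|D_\gamma\cap[s,s+u]|\geq u/2\ \ \forall\,u\leq1/j\},\\
W_j&:=\{(\gamma,t):t\in D_\gamma^j,\ |D^j_\gamma\cap[t,t+u]|\geq(1-\varepsilon)u\ \ \forall\,u\leq1/j\}.
\end{align*}
Each $D^j_\gamma$ is compact. Let $\Lambda$ be the product of $\pi\llcorner\Gamma_L$ and Lebesgue measure. By the density theorem, the Borel sets $W_j$ increase to $\Lambda$-almost all of $\{(\gamma,t):t\in D_\gamma\}$. The images of $\Lambda\llcorner W_j$ under $(\gamma,t)\mapsto\gamma(t)$ therefore increase to $\sigma_L\llcorner K$. For some $j$, the $\mu$-density of this image exceeds $1/2N$ on a set of positive measure. Fix such a $j$ and a Lebesgue point $x_0\in K$ in that set. For all small $r$,
\begin{equation}\label{eq:mass}
\Lambda(W)\gtrsim r^p,\qquad\text{where }W:=\{(\gamma,t)\in W_j:\gamma(t)\in B(x_0,r)\}.
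\end{equation}

By \eqref{eq:nu} there are arbitrarily small $\rho$ with $\nu(B(f(x_0),\rho))\leq N\rho^p$. Given $\rho$, let $r$ be the largest number of the form $3\cdot4^{-k}$ with $3\omega(x_0,6r)\leq\rho$. By \eqref{eq:doubling}, $r\to0$ as $\rho\to0$, and $\rho\lesssim\omega(x_0,r)$. We may therefore fix $r\leq\min\{1/j,r_*/24\}$ of this form for which \eqref{eq:mass} holds and, with $\alpha:=\omega(x_0,r)$,
\begin{equation}\label{eq:room}
\nu\big(B(f(x_0),3\omega(x_0,6r))\big)\lesssim\alpha^p.
\end{equation}

\emph{Step 5: The forest.}
Apply Theorem \ref{thm:cubes} to $K$, and set $a(Q):=2\omega(x_Q,3\ell(Q))$ and $y_Q:=f(x_Q)$. Each $x\in K$ has a radius $s\leq\varepsilon r$ of the form $3\cdot4^{-i}$ with $4\omega(x,5s)\leq\varepsilon\alpha s/r$. Any cube $S$ of size $s$ that meets $U(x,s)$ has $B(x_S,3s)\subset B(x,5s)$, and so
\begin{equation}\label{eq:low}
a(S)/\alpha\leq\varepsilon\ell(S)/r\qquad\text{and}\qquad\ell(S)\leq\varepsilon r.
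\end{equation}
By compactness, finitely many cubes satisfying \eqref{eq:low} cover $K$. Take as leaves the maximal ones that meet $B(x_0,2r)$, and let $\mathcal T$ consist of the leaves and their ancestors of size at most $r$.

After dividing distances in $X$ by $r$ and distances in $Y$ by $\alpha$, this is a forest satisfying \ref{F3}. In the situation of \ref{F2}, both $x_S$ and $x_{S'}$ lie in $B(x_Q,3\ell(Q))$, so \ref{F2} holds. Every cube of $\mathcal T$ lies in $B(x_0,3r)$, and the bounds on $\sum\ell(Q)^p$ in \ref{F1} follow from \eqref{eq:regular} and \eqref{eq:centres}. Moreover,
\[B\big(f(x_Q),\omega(x_Q,3\ell(Q))\big)\subset B\big(f(x_0),3\omega(x_0,6r)\big)\qquad\forall\,Q\in\mathcal T.\]
Thus the bound on $\sum a(Q)^p$ follows from \eqref{eq:centres}, \eqref{eq:packing} and \eqref{eq:room}.

\emph{Step 6: The random path.}
Choose $(\gamma,t)$ according to $\Lambda\llcorner W/\Lambda(W)$ and let $J=D^j_\gamma\cap[t,t+r/L]$. The leaves cover $\gamma(J)$. We claim that there is a path of leaves meeting $\gamma(J)$, from the leaf containing $\gamma(t)$ to the leaf containing $\gamma(\max J)$, whose total gap is at most $\varepsilon r$.

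To see this, let $J_S$ be the closure of $J\cap\gamma^{-1}(S)$. Given $S_i$ with $s_i:=\max J_{S_i}<\max J$, choose the leaf $S_{i+1}$ to minimise $s_i':=\inf(J_{S_{i+1}}\cap(s_i,\infty))$. The intervals $(s_i,s_i')$ are disjoint from each other and from $J$, so their total length is at most $\varepsilon r/L$. Also $\dist(S_i,S_{i+1})\leq L(s_i'-s_i)$. Once $s_i=\max J$, append the required final leaf, which is at distance zero. This proves the claim.

Among such paths, choose one of least total gap by a fixed rule. It depends only on the two end leaves and on the set of leaves meeting $\gamma(J)$, and so it is a $\Lambda$-measurable function of $(\gamma,t)$. After rescaling, \ref{P2} holds.

Suppose that the path has a leaf below $Q$. Then $\gamma(s)\in Q$ for some $s\in J$. By the definition of $D^j_\gamma$, the set of $u\in D_\gamma\cap[t,t+2r/L]$ with $\gamma(u)\in B(x_Q,2\ell(Q))$ has measure at least $\ell(Q)/2L$. By Fubini's theorem, the $\Lambda$-measure of this event is at most
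\[\frac{2L}{\ell(Q)}\cdot\frac{2r}{L}\,\sigma_L\big(K\cap B(x_Q,2\ell(Q))\big)\lesssim r\,\ell(Q)^{p-1}.\]
Together with \eqref{eq:mass}, this gives \ref{P1}. By Proposition \ref{prop:gaps},
\begin{equation}\label{eq:short}
\mathbb E\,d(y_{S_1},y_{S_m})\lesssim\varepsilon^{1-1/p}\alpha.
\end{equation}

On the other hand, $\max J-t\geq r/2L$ and the leaves have diameter at most $\varepsilon r$. Hence $d(x_{S_1},x_{S_m})\geq r/4L^2$ and $d(x_0,x_{S_1})\leq2r$. By \eqref{eq:doubling} and \eqref{eq:weak},
\[\alpha\leq2\omega(x_{S_1},3r)\lesssim\omega(x_{S_1},r/4L^2)\lesssim d(y_{S_1},y_{S_m}).\]
No implicit constant depends on $\varepsilon$, so this contradicts \eqref{eq:short} when $\varepsilon$ is small. This proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}]
By Kirchheim's theorem we may assume that $E=\varphi(F)$, with $F\subset\mathbb R^n$ compact and $\varphi$ biLipschitz. Let $\mu$ be the image of Lebesgue measure on $F$. It is comparable to $\Hm^n\llcorner E$ and has positive and finite $n$-densities almost everywhere. By Fubini's theorem, the restrictions of $\varphi$ to parallel lines give an Alberti representation of $\mu$. Apply Theorem \ref{thm:alberti} with $p=n$.
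\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:parts}]
Positivity of the lower densities and the $5r$-covering lemma show that $\Hm^n$ is $\sigma$-finite on $X$ and on $Y$. So each space is the union of a rectifiable and a purely unrectifiable Borel set. Apply Theorem \ref{thm:pointwise} to $f$ on the rectifiable part of $X$, and to $f^{-1}$ on the rectifiable part of $Y$. Let $R_X$ and $R_Y$ be the unions of the resulting compact sets. Then $R=R_X\cup f^{-1}(R_Y)$ and $P=X\setminus R$ have the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jacobian}]
Apply Theorem \ref{thm:pointwise} to $E=\{H_f<\infty\}$, with $\nu$ Lebesgue measure. Let $x$ be a density point of one of the resulting sets $K\subset E$. For $y$ near $x$ there is a $z\in K$ with $|x-y|\leq|x-z|\leq2|x-y|$. Since $H_f(x)<\infty$, it follows that $|f(y)-f(x)|=O(|y-x|)$. By Stepanov's theorem, $f$ is differentiable almost everywhere in $K$. At density points of $K$, the lower biLipschitz bound forces the derivative to be injective.
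\end{proof}

\section{Quasisymmetric Pieces Imply Uniform Rectifiability}\label{sec:ur}
For a quantitative statement we cannot pass to a density point, since we have no control of the scale at which the domain becomes dense. Instead we use Proposition \ref{prop:gaps} to show that, inside every cube, the subcubes on which the map contracts strongly miss a fixed proportion of the volume. This can be iterated, whether or not the part that is missed belongs to the domain.

\begin{theorem}\label{thm:pieces}
Let $n\geq2$ and let $Y$ be Ahlfors $n$-regular with constant $C_0$. Let $E\subset[0,1]^n$ be measurable, let $g\colon E\to Y$ be $\eta$-quasisymmetric and set $\lambda=\diam g(E)$. For every $\tau>0$ there is a measurable $F\subset E$ with $|E\setminus F|\leq3\tau$ such that
\[\lambda|x-y|/L\leq d(g(x),g(y))\leq L\lambda|x-y|\qquad\forall\,x,y\in F,\]
where $L$ depends only on $n$, $C_0$, $\eta$ and $\tau$.
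\end{theorem}

\begin{proof}
Implicit constants will depend only on $n$, $C_0$, $\eta$ and $\tau$. We may assume that $|E|\geq\tau$. We use the half-open $4$-adic subcubes of $Q_0=[0,1)^n$, with $\ell(Q)$ the side length. Call $Q$ \emph{heavy} if $|E\cap R|\geq\tau|R|$ for every cube $R\supset Q$. The points of $E$ that lie in some cube that is not heavy have total measure at most $\tau$.

For heavy $Q$, let $5Q$ be the closed concentric cube of side $5\ell(Q)$ and set
\[a(Q):=\diam g(E\cap5Q),\qquad\delta(Q):=a(Q)/\ell(Q).\]
Then $\delta(Q_0)=\lambda$. Since $|E\cap Q|\geq\tau|Q|$, we may fix $x_Q\in E\cap Q$ at distance at least $\tau\ell(Q)/4n$ from the complement of $Q$. By quasisymmetry,
\begin{equation}\label{eq:qs}
a(Q)\leq2\eta(3/\kappa)\,d(g(x),g(y))\qquad\text{if }x\in E\cap Q,\ y\in E,\ |x-y|\geq\kappa\ell(Q).
\end{equation}

We record two consequences. First, let $Q_i$ be disjoint heavy subcubes of $R$. By \eqref{eq:qs}, $d(g(x_{Q_i}),g(x_{Q_j}))\gtrsim a(Q_i)$ for $i\neq j$. For a small constant $c$, the balls $B(g(x_{Q_i}),c\,a(Q_i))$ are therefore disjoint, and they lie in $B(g(x_R),2a(R))$. Ahlfors regularity gives
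\begin{equation}\label{eq:pack}
\sum_ia(Q_i)^n\lesssim a(R)^n.
\end{equation}
Second, a heavy cube $Q$ contains two points of $E$ at distance at least $\tau^{1/n}\ell(Q)/2$. Applying \eqref{eq:qs} to its parent $\hat Q$ gives a constant $C_1\geq1$ such that
\begin{equation}\label{eq:parent}
\delta(\hat Q)\leq C_1\delta(Q).
\end{equation}

For a heavy cube $R$, let $\mathcal S(R)$ be the family of maximal heavy cubes $S\subset R$ with $\delta(S)\leq\varepsilon\delta(R)$. We claim that, if $\varepsilon>0$ is a small enough constant, then
\begin{equation}\label{eq:miss}
\sum_{S\in\mathcal S(R)}|S|\leq(1-\varepsilon)|R|.
\end{equation}
Suppose not. Then a finite subfamily $\mathcal S$ has total volume greater than $(1-\varepsilon)|R|$. Rescale both metrics so that $\ell(R)=a(R)=1$. The cubes of $\mathcal S$ and their ancestors in $R$ form a forest with leaves $\mathcal S$. Set $y_S=g(x_S)$. Condition \ref{F1} holds with $p=n$ by \eqref{eq:pack}, \ref{F2} holds because $x_S,x_{S'}\in5Q$, and \ref{F3} holds by the definition of $\mathcal S(R)$. We assume that $\varepsilon<\min\{1/8,1/C_1\}$, so that $\ell(S)\leq1/16$ for all $S\in\mathcal S$ by \eqref{eq:parent}.

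Choose uniformly a unit segment crossing $R$ parallel to the first axis. The length of the part not covered by $\mathcal S$ has expectation less than $\varepsilon$. Condition on this length being at most $1/4$, an event of probability at least $1/2$. Let $S_1,\dots,S_m$ be the leaves that the segment meets, in order. This random path satisfies \ref{P1} with $C=2$, and \ref{P2} with $2\varepsilon$ in place of $\varepsilon$. By Proposition \ref{prop:gaps},
\[\mathbb E\,d(y_{S_1},y_{S_m})\lesssim\varepsilon^{1-1/n}.\]
However, $|x_{S_1}-x_{S_m}|\geq1-\frac14-\frac2{16}>\frac12$, and so $d(y_{S_1},y_{S_m})\geq1/2\eta(6)$ by \eqref{eq:qs}. Since $n\geq2$, this is a contradiction for small $\varepsilon$, and \eqref{eq:miss} follows.

Set $\mathcal G_0=\{Q_0\}$ and $\mathcal G_{i+1}=\bigcup_{R\in\mathcal G_i}\mathcal S(R)$, and fix the least $k\geq1$ with $(1-\varepsilon)^k\leq\tau$. By \eqref{eq:miss}, the cubes of $\mathcal G_k$ have total volume at most $\tau$. By maximality and \eqref{eq:parent}, each $R\in\mathcal G_i$ has $\delta(R)\geq(\varepsilon/C_1)^i\lambda$. Let $Q$ be a heavy cube contained in no member of $\mathcal G_k$, and take the largest $i$ for which $Q$ lies in some $R\in\mathcal G_i$. Then
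\[\delta(Q)>\varepsilon\delta(R)\geq(\varepsilon/C_1)^k\lambda.\]
In the other direction, \eqref{eq:pack} shows that the maximal heavy cubes with $\delta(Q)>T\lambda$ have total volume $\lesssim T^{-n}$. This is at most $\tau$ for a suitable constant $T$.

Let $F$ be obtained from $E\cap Q_0$ by removing these cubes, the cubes of $\mathcal G_k$ and the cubes that are not heavy. Then $|E\setminus F|\leq3\tau$, and every cube $Q$ that meets $F$ has $\delta(Q)$ comparable to $\lambda$. Given distinct $x,y\in F$, choose $Q\ni x$ with $\ell(Q)/4<|x-y|\leq\ell(Q)$. By \eqref{eq:qs},
\[a(Q)/2\eta(12)\leq d(g(x),g(y))\leq a(Q),\]
and $a(Q)$ is comparable to $\lambda|x-y|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
That (1) implies (2) is trivial.

Suppose that $Z$ is uniformly $n$-rectifiable and $f\colon Z\to X$ is an $\eta$-quasisymmetric homeomorphism. Note that $\eta(1)\geq1$. Let $x=f(z)$ and $r\leq\diam X$. By Ahlfors regularity there is an $x'=f(z')$ with $r\lesssim d(x,x')\leq r/\eta(1)$. With $s=d(z,z')$, we have $f(B(z,s))\subset B(x,r)$. Let $\varphi\colon E\to B(z,s)$ be given by Lemma \ref{lem:schul}. Then $g=f\circ\varphi$ is quasisymmetric, with a distortion function independent of $x$ and $r$. Since $|E|\geq c$, there are $u,v\in\varphi(E)$ with $d(u,v)\geq c^{1+1/n}s$. Both $z$ and $z'$ are within $2s$ of $u$, so
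\[d(x,x')\leq2\eta(2c^{-1-1/n})\,d(f(u),f(v)).\]
Thus $\diam g(E)\gtrsim r$, and (2) implies (3).

Finally, given $g\colon E\to B(x,r)$ as in (3), apply Theorem \ref{thm:pieces} with $\tau=\theta/6$. Then $|F|\geq\theta/2$ and $\theta r\leq\lambda\leq2r$. So $g|_F$ is $2Lr$-Lipschitz and $\Hm^n(g(F))\gtrsim r^n$, which is (1).
\end{proof}

It remains to show that $n=1$ must be excluded.

\begin{prop}\label{prop:one}
There is a compact uniformly $1$-rectifiable space that is quasisymmetrically homeomorphic to a purely $1$-unrectifiable, Ahlfors $1$-regular space.
\end{prop}

\begin{proof}
Let $\nu$ be a singular doubling probability measure on $[0,1]$, see \cite{BA}. We define a family $\mathcal C$ of half-open dyadic intervals. It contains $[0,1)$ and, with each $J$, the maximal dyadic $I\subset J$ satisfying $\nu(I)/|I|\geq2\nu(J)/|J|$. These $I$ cover at most half of the length of $J$ and, by singularity, $\nu$-almost all of $J$. Hence $\nu$-a.e.\ point lies in infinitely many members of $\mathcal C$, whereas every dyadic $J$ satisfies
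\begin{equation}\label{eq:carleson}
\sum_{I\in\mathcal C,\,I\subset J}|I|\leq2|J|.
\end{equation}

For $m$ equal to $\nu$ or to Lebesgue measure $\mathcal L$, and $x<y$ in $[0,1)$, let $d_m(x,y)$ be the supremum of $m(I)$ over $I=[x,y]$ and over all $I\in\mathcal C$ containing exactly one of $x$ and $y$. This defines a metric. Its completion $X_m$ is compact and has only countably many new points. A dyadic interval $J$ has $d_m$-diameter at most $m(J)$, and $d_m(x,y)\geq m([x,y])$. Since $m$ is doubling, a ball of radius $r\leq1$ therefore has $m$-measure comparable to $r$. So $X_m$ is Ahlfors $1$-regular and $m$ is comparable to $\Hm^1$.

Let $\rho=d_{\mathcal L}(x,y)$. All intervals in the supremum lie in $[x-2\rho,x+2\rho]$, and one of them has length $\rho$. Thus $d_\nu(x,y)$ is comparable to both $\nu([x-\rho,x+\rho])$ and $\nu([y-\rho,y+\rho])$. The doubling and reverse doubling properties of $\nu$ show that the identity extends to a quasisymmetric homeomorphism $X_{\mathcal L}\to X_\nu$.

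For a dyadic interval $J$, define on $J$
\[h(x):=x+\sum_{I\in\mathcal C,\,I\subset J}|I|\big(\mathbf 1_{x\geq\inf I}+\mathbf 1_{x\geq\sup I}\big).\]
Then $d_{\mathcal L}(x,y)\leq|h(x)-h(y)|$ and, by \eqref{eq:carleson}, $h(J)$ lies in an interval of length $5|J|$. Every ball in $X_{\mathcal L}$ of radius at most $1$ contains a dyadic interval of comparable length. The $1$-Lipschitz maps $h^{-1}$ thus show that $X_{\mathcal L}$ is uniformly $1$-rectifiable.

Suppose that $\varphi\colon D\to([0,1),d_\nu)$ is biLipschitz, with $D\subset\mathbb R$ compact and $|D|>0$. Then there is a density point $t$ of $D$ such that $\varphi(t)$ lies in arbitrarily small $I\in\mathcal C$. Each such $I$ has diameter at most $\nu(I)$ and is at distance at least $\nu(I)$ from its complement. So $D$ misses a fixed proportion of arbitrarily small intervals centred at $t$, a contradiction. Hence $X_\nu$ is purely $1$-unrectifiable.
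\end{proof}

\end{document}
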